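\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[hmargin=2.7cm,vmargin=2.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{hyp}{Assumption}
\setlist[enumerate,1]{itemsep=1mm,label=\roman*)}
\DeclareMathOperator*{\wlim}{w-lim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\mathrm{Re}}
\renewcommand{\Im}{\mathrm{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\Y}{\mathscr{Y}}
\newcommand{\K}{\mathscr{K}}
\newcommand{\St}{\mathscr{S}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\W}{\mathscr{W}}
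\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Soliton resolution and radiative decay in the classical Yukawa theory]{Radiationless solutions, soliton resolution and radiative decay in the classical Yukawa theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study all finite energy solutions of the Schr\"odinger--Klein--Gordon system with confined nucleons, which is the classical limit of the Yukawa model. Ammari, Falconi and Olivieri conjectured that this system inherits the asymptotic completeness of the quantum theory. We show that the strong form of the conjecture fails for every potential, cutoff and mass, and that the weak form fails too. We then prove a statement that replaces them. In dimension $d\geq3$, every solution is the sum of a free wave and of a part attracted by a compact set of solutions that neither emit nor absorb radiation. When the nucleons move along a line, in an exponentially steep trap and with a positive cutoff, we prove that this set consists exactly of the stationary states. This gives soliton resolution for arbitrarily large data, with no genericity or spectral assumption. If the level spacings exceed the meson mass and the nucleon mass is below an explicit bound, then almost every solution, whatever its energy, decays to the ground state.
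\end{abstract}

\maketitle

\section{Introduction}

An excited atom or nucleus emits radiation and settles into a stationary state. For the Yukawa model of confined nucleons coupled to a massive quantized meson field, this picture is made precise by the asymptotic completeness theorem of Derezi\'nski and G\'erard \cite{DG}. Every state is a superposition of bound states accompanied by asymptotically free mesons. In particular, the states that emit no meson, the states that absorb none, and the bound states form one and the same space.

When $\hslash\to0$ and the number of nucleons is of order $\hslash^{-1}$, the quantum dynamics converges \cite{AF} to the flow of the Schr\"odinger--Klein--Gordon (S-KG) system
\begin{equation}\label{eq:skg}
i\partial_tu=(-\Delta+V+\varphi_z)u\,,\qquad i\partial_tz=\omega z+F_u\,.
\end{equation}
Here $V$ is a confining potential, $\omega(k)=\sqrt{k^2+m^2}$, $\varphi_z$ is the smeared meson field, and $F_u$ is the source produced by the density $|u|^2$. Ammari, Falconi and Olivieri \cite{AFO} extended this limit to infinite times. They showed that the quantum asymptotic fields converge to the classical wave operators
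\[
\Lambda^\pm(u(0),z(0))=\wlim_{t\to\pm\infty}e^{it\omega}z(t)\,,
\]
and that the Wigner measures of bound states are carried by the \emph{radiationless} sets $\K^\pm=\{\Lambda^\pm=0\}$. The first problem in their concluding section asks for the classical counterpart of \cite{DG}. Writing $\St$ for the set of stationary states (solitons), they expected
\begin{equation}\label{eq:conj}
\K^+=\K^-\quad\text{(weak form)},\qquad\qquad \K^+=\St=\K^-\quad\text{(strong form)}.
\end{equation}
Their second problem asks for \emph{radiative decay}, that is, relaxation to the classical ground state, in analogy with \cite{HS}.

These questions belong to a wider program, in which Bohr's transitions are interpreted as global attraction to stationary orbits in a Hamiltonian field theory \cite{Ko,CKK}. Attraction of all finite energy solutions is known in models where the nonlinearity acts through finitely many degrees of freedom. Examples are a classical particle in a wave field \cite{KSK}, and a Klein--Gordon field coupled to an oscillator or to a single mean-field mode \cite{KK1,KK2}. For nonlinear Schr\"odinger equations, selection of the ground state is known for small solutions and finitely many bound states, see for instance \cite{SW}. For a trap with infinitely many bound states, Chen and Mezher \cite{CM1,CM2} derive a cascade equation in a weak coupling limit and prove relaxation for the limiting equation. We are not aware of a large data theorem for a Schr\"odinger field in a prescribed trap, coupled to a radiation field at fixed coupling.

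Our contribution has four parts. The first two include the setting of \cite{AFO}.

\begin{enumerate}
\item \emph{The compact attractor} (Theorem \ref{thm:attr}). Let $d\geq3$ and $\K=\K^+\cap\K^-$. At bounded mass and energy $\K$ is compact, and every solution satisfies
\begin{equation}\label{eq:intro}
\dist\Big(\big(u(t),\,z(t)-e^{-it\omega}\Lambda^\pm\big),\ \K\Big)\longrightarrow0\qquad(t\to\pm\infty)\,.
\end{equation}
The distance is global in space, so no slowly spreading remainder is left.

\item \emph{Both conjectures \eqref{eq:conj} are false.} The strong form fails for every potential, cutoff and mass (Theorem \ref{thm:strong}). The weak form fails for every nonresonant harmonic trap in dimension $d\geq2$ and every nonzero cutoff (Corollary \ref{cor:harm}). With a compactly supported cutoff, even the identity $\K=\St$ can fail (Theorem \ref{thm:rot}).

\item \emph{Soliton resolution} (Theorem \ref{thm:sol}). Suppose that the nucleons move along a line in $\R^d$, that $V$ grows at least exponentially at one end, and that the cutoff is positive and exponentially decaying, for instance a Gaussian. Then $\K=\St$, so \eqref{eq:intro} is the resolution of every finite energy solution into a stationary state and a free wave. The mass, the energy and the coupling are arbitrary, and no Fermi golden rule or nonresonance condition is assumed.

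\item \emph{Radiative decay} (Theorem \ref{thm:decay}). In the same setting, suppose that the level spacings of $-\Delta+V$ exceed $m$ and that the mass is below an explicit bound. Then all solutions outside a meagre and Gaussian null set converge to the ground state plus a free wave, with no restriction on the energy.
\end{enumerate}

We do not prove iii) and iv) for nucleons moving in all of $\R^d$. By ii), the former is false in general under the assumptions of \cite{AFO}. Within those assumptions we obtain an approximate version for elongated traps, valid for all large times (Corollary \ref{cor:cigar}). Throughout, the mesons converge in the energy norm and the nucleons in $L^2$.

The proof of i) uses the double Duhamel argument by which Tao \cite{Tao} built compact attractors in dimension $d\geq5$. We reach $d=3$ because conservation of mass removes the monopole radiation, which is worth two dimensions. The argument for ii) is topological. The solutions it produces play the role of the stable directions of excited states found in \cite{TY}, but no linearization is needed. The use of Titchmarsh's convolution theorem in iii) is due to A.\,I.~Komech and A.\,A.~Komech \cite{KK1}, and dissipation by waves escaping transversally appears in \cite{BDB}. The new point is that the radiation only sees $|u|^2$ and not $u$, and we apply Titchmarsh's theorem to the hydrodynamic form of the Schr\"odinger equation. Part iv) rests on the instability of negative energy modes coupled to a continuum, for which see \cite{Cu}.

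\medskip
\noindent\emph{Outlook of the article}: Section \ref{sec:model} fixes the model, and Section \ref{sec:est} contains the estimates used throughout. The four results above are proved in Sections \ref{sec:attr} to \ref{sec:decay}, in the same order. Section \ref{sec:open} lists some remaining questions.

\section{The Schr\"odinger--Klein--Gordon system}\label{sec:model}

\subsection{Hamiltonian and flow}
Let $1\leq n\leq d$, and identify $\R^n$ with $\R^n\times\{0\}\subset\R^d$. The nucleons move in $\R^n$ and the mesons in $\R^d$. The following hypotheses are in force everywhere.

\begin{hyp}\label{hyp:1}
\leavevmode
\begin{itemize}
\item[(A1)] $V\in L^1_{\rm loc}(\R^n)$, and $V(x)\geq C_0\langle x\rangle^{1+\nu}$ for some $C_0>0$ and $0<\nu\leq1$.
\item[(A2)] $\omega(k)=\sqrt{k^2+m^2}$ with $m>0$.
\item[(A3)] $\lambda_x(k)=e^{ik\cdot x}\omega(k)^{-1/2}\chi(k)$, where $\chi$ is a Schwartz function on $\R^d$.
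\end{itemize}
\end{hyp}

The setting of \cite{AFO} is $n=d$ and $\chi\in C_0^\infty$. We write $\|\cdot\|$ for $L^2$ norms, with scalar products antilinear on the left, and $\xi_t=e^{-it\omega}\xi$. The form sum $h=-\Delta+V$ has compact resolvent. Its eigenvalues, repeated with multiplicity, are $e_1\leq e_2\leq\cdots$. In \eqref{eq:skg},
\[
\varphi_z(x)=2\Re\langle\lambda_x,z\rangle\,,\qquad F_u=\int_{\R^n}\lambda_x\,|u(x)|^2\dd x\,.
\]
We use the spaces
\[
\X=\D(\sqrt h)\oplus\D(\sqrt\omega)\ \subset\ \Y=L^2(\R^n)\oplus\D(\sqrt\omega)\ \subset\ \mathscr Z=L^2(\R^n)\oplus L^2(\R^d)\,.
\]
One has $\|\varphi_z\|_{W^{1,\infty}}\leq C\|z\|$ and $\|\omega^sF_u\|\leq C_s\|u\|^2$ for all $s$. Hence the nonlinearity is a bounded quadratic map on $\X$. By the usual fixed point argument, \eqref{eq:skg} generates a global flow $\Phi_t$ of smooth diffeomorphisms of $\X$; see also \cite{CA} on the Cauchy problem. The flow conserves the \emph{mass} $\|u\|$ and the energy
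\begin{equation}\label{eq:energy}
\begin{split}
\E(u,z)&=\langle u,hu\rangle+\langle z,\omega z\rangle+2\Re\langle F_u,z\rangle\\
&=\langle u,hu\rangle-\|\omega^{-1/2}F_u\|^2+\|\omega^{1/2}z+\omega^{-1/2}F_u\|^2\,.
\end{split}
\end{equation}
For $\delta>0$, set
\[
\X_\delta=\{(u,z)\in\X:\|u\|=\delta\}\,,\qquad \X_{\delta,E}=\{U\in\X_\delta:\E(U)\leq E\}\,.
\]
Weak convergence of points $U=(u,z)$ always refers to $\X$, and it implies that $u$ converges in $L^2$. By \eqref{eq:energy}, the set $\X_{\delta,E}$ is weakly compact and metrizable. Bounded sets have bounded orbits, and in particular
\begin{equation}\label{eq:moment}
\sup_t\int\langle x\rangle^{1+\nu}|u(t,x)|^2\dd x\leq C\,,
\end{equation}
uniformly for data in a bounded subset of $\X$.

\subsection{Stationary and radiationless states}
The set of stationary states is
\[
\St=\big\{(u,z)\in\X:\ z=-\omega^{-1}F_u\ \text{ and }\ (h+\varphi_z)u=\mu u\ \text{ for some }\mu\in\R\big\}\,.
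\]
The corresponding solutions are $(e^{-i\mu t}u,z)$.

The lowest eigenvalue of $h+\varphi_z$ is simple \cite{FS}, with a positive normalized eigenfunction $\psi_z$. If $z_j\rightharpoonup z$, then $\varphi_{z_j}\to\varphi_z$ boundedly and pointwise. Therefore $(\varphi_{z_j}-\varphi_z)h^{-1}\to0$ in norm, and $\psi_{z_j}\to\psi_z$ in $L^2$.

By weak compactness, $\E$ has a minimizer on $\X_\delta$, called a \emph{ground state}. Minimizing in each variable separately shows that it belongs to $\St$, and that its first component is a multiple of $\psi_z$.

Finally, with $\Lambda^\pm$ as in the introduction, we put
\[
\K^\pm=\{U\in\X:\Lambda^\pm U=0\}\,,\qquad\K=\K^+\cap\K^-\,.
\]

\section{Technical estimates}\label{sec:est}

\subsection{Weak continuity}

\begin{lemma}\label{lem:weak}
If $U_j\rightharpoonup U$, then $\Phi_tU_j\rightharpoonup\Phi_tU$ for every $t$. The same holds with $\Phi_tU_j$ replaced by a uniformly bounded sequence of curves in $\X$ that start at $U_j$ and solve \eqref{eq:skg} up to errors tending to zero in $L^\infty(\R;\mathscr Z)$.
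\end{lemma}

\begin{proof}
Let $\zeta_j=z_j(0)-z(0)$ and $w_j(t)=z_j(t)-z(t)-e^{-it\omega}\zeta_j$. For $t\geq0$ in a bounded interval,
\begin{align*}
\|w_j(t)\|&\leq o(1)+C\int_0^t\|u_j-u\|\dd s\,,\\
\|u_j(t)-u(t)\|&\leq o(1)+C\int_0^t\|w_j\|\dd s+\int_0^t\|\varphi_{e^{-is\omega}\zeta_j}\,u(s)\|\dd s\,.
\end{align*}
The last integral tends to zero by dominated convergence, because $\zeta_j\rightharpoonup0$. Gronwall's lemma and the boundedness in $\X$ give the claim. Negative times are treated in the same way.
\end{proof}

The existence of $\Lambda^\pm$ and the formula in the next lemma are taken from \cite{AFO}. We recall the short proof because we need the uniformity. Let $\mathcal T=C_0^\infty(\R^d\smallsetminus\{0\})$.

\begin{lemma}\label{lem:wave}
The limits $\Lambda^\pm U$ exist weakly in $\D(\sqrt\omega)$, and $\Lambda^\pm\Phi_t=e^{-it\omega}\Lambda^\pm$. For $\xi\in\mathcal T$,
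\begin{equation}\label{eq:cook}
\langle\xi,\Lambda^\pm U\rangle=\langle\xi_T,z(T)\rangle-i\int_T^{\pm\infty}\langle\xi_t,F_{u(t)}\rangle\dd t\,,\qquad|\langle\xi_t,F_{u(t)}\rangle|\leq C_\xi\langle t\rangle^{-1-\nu}\,,
\end{equation}
uniformly for $U$ in a bounded set. Moreover:
\begin{enumerate}
\item If $U_j\rightharpoonup U$, then $\Lambda^\pm U_j\rightharpoonup\Lambda^\pm U$.
\item Every weak limit point of $\Phi_tU$ as $|t|\to\infty$ belongs to $\K$.
\item If $\{z(t):\pm t\geq0\}$ is relatively compact in $L^2$, then $U\in\K^\pm$. In particular $\St\subset\K$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|\langle\xi_t,\lambda_x\rangle|\leq C_\xi\langle x\rangle^{1+\nu}\langle t\rangle^{-1-\nu}$. This follows from nonstationary phase if $|x|\leq c_\xi|t|$, and is trivial otherwise. Together with \eqref{eq:moment} it gives the bound in \eqref{eq:cook}. Duhamel's formula, the boundedness of $z(t)$ and the density of $\mathcal T$ then give the existence of the limits and the identity in \eqref{eq:cook}. The intertwining relation follows from the definition.

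Statement i) follows from \eqref{eq:cook}, Lemma \ref{lem:weak} and dominated convergence. The group $e^{-it\omega}$ tends weakly to zero, uniformly on compact sets. This gives iii), and it gives ii) when combined with i) and the intertwining relation.
\end{proof}

\subsection{Dispersive estimates}
For a Schwartz function $f$ set $K_f(t,y)=\int e^{it\omega(k)+ik\cdot y}f(k)\dd k$. We use the classical bound \cite[\S7.2]{H2}
\begin{equation}\label{eq:disp}
\sup_y|K_f(t,y)|\leq C_f\langle t\rangle^{-d/2}\,.
\end{equation}
By density it implies that $\|\varphi_{e^{-it\omega}\zeta}\|_\infty\to0$ as $|t|\to\infty$, for every $\zeta\in L^2$. Subtracting the monopole $\lambda_0$ improves the decay.

\begin{lemma}\label{lem:kernel}
Let $d\geq3$. For all $x,x'$ and $t\geq0$,
\[
\big|\langle\lambda_x-\lambda_0,\,\omega e^{it\omega}(\lambda_{x'}-\lambda_0)\rangle\big|\leq C\langle x\rangle^{1+\nu}\langle x'\rangle^{1+\nu}\langle t\rangle^{-2-\nu/2}\,.
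\]
\end{lemma}

\begin{proof}
We may assume $t\geq1$. With $K=K_{|\chi|^2}$, the scalar product equals
\[
K(t,x'-x)-K(t,x')-K(t,-x)+K(t,0)\,.
\]
If $\max(|x|,|x'|)\geq\sqrt t$, the claim follows from \eqref{eq:disp}. Otherwise this second difference is at most $|x||x'|\sup_{|y|\leq2\sqrt t}|\nabla_y^2K(t,y)|$. Since $k_je^{it\omega}=(it)^{-1}\omega\,\partial_je^{it\omega}$, an integration by parts gives
\[
K_{k_jf}=\frac it\big(K_{\partial_j(\omega f)}+iy_jK_{\omega f}\big)\,.
\]
Hence $|K_{k_jf}|\leq C\langle y\rangle t^{-5/2}$. Using the identity once more, $|K_{k_jk_lf}|\leq Ct^{-5/2}(1+\langle y\rangle^2/t)$. The second difference is therefore at most $C|x||x'|t^{-5/2}$.
\end{proof}

\section{Scattering theory: the compact attractor}\label{sec:attr}

\begin{thm}\label{thm:attr}
Let $d\geq3$, $\delta>0$ and $E\in\R$. The invariant set $\K\cap\X_{\delta,E}$ is compact in $\Y$. For every $U\in\X_{\delta,E}$,
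\begin{equation}\label{eq:attr}
\lim_{t\to\pm\infty}\dist_\Y\Big(\big(u(t),\,z(t)-e^{-it\omega}\Lambda^\pm U\big),\ \K\cap\X_{\delta,E}\Big)=0\,.
\end{equation}
Moreover, $U\in\K^\pm$ if and only if $\{\Phi_tU:\pm t\geq0\}$ is relatively compact in $\Y$.
\end{thm}

\begin{proof}
Put $y=z+\delta^2\omega^{-1}\lambda_0$. By conservation of mass,
\[
i\partial_ty=\omega y+G(t)\,,\qquad G(t)=\int(\lambda_x-\lambda_0)|u(t,x)|^2\dd x\,.
\]
Also $e^{it\omega}y(t)\rightharpoonup\Lambda^\pm U$ in $\D(\sqrt\omega)$ as $t\to\pm\infty$. Thus $y(0)-\Lambda^\pm U$ is the weak limit of $i\int_0^{\pm T}e^{is\omega}G(s)\dd s$ as $T\to\infty$. Pairing the two representations, and taking the two limits one after the other, we find
\begin{equation}\label{eq:Q}
\begin{split}
Q(U)&:=\big\langle y(0)-\Lambda^-U,\ \omega\,(y(0)-\Lambda^+U)\big\rangle\\
&=-\int_0^\infty\!\!\int_0^\infty\big\langle G(-s'),\,\omega e^{i(s+s')\omega}G(s)\big\rangle\dd s\dd s'\,.
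\end{split}
\end{equation}
By Lemma \ref{lem:kernel} and \eqref{eq:moment}, the integrand is bounded by $C\langle s+s'\rangle^{-2-\nu/2}$, uniformly on $\X_{\delta,E}$. By Lemma \ref{lem:weak} and dominated convergence, $Q$ is \emph{weakly continuous} on $\X_{\delta,E}$.

The set $\K\cap\X_{\delta,E}$ is weakly compact by Lemma \ref{lem:wave}, and on it $Q=\|\sqrt\omega\,y\|^2$. So weak convergence in this set implies convergence of $\|\sqrt\omega\,y\|$, and hence convergence in $\Y$. This proves compactness.

We prove \eqref{eq:attr} for $t\to+\infty$, the other case being identical. Let $r(t)=y(t)-e^{-it\omega}\Lambda^+U$, so that $e^{it\omega}r(t)\rightharpoonup0$. The intertwining relation gives
\[
Q(\Phi_tU)=\|\sqrt\omega\,r(t)\|^2+\big\langle\Lambda^+U-\Lambda^-U,\ \omega e^{it\omega}r(t)\big\rangle=\|\sqrt\omega\,r(t)\|^2+o(1)\,.
\]
Any sequence $t_j\to\infty$ has a subsequence along which $\Phi_{t_j}U\rightharpoonup U_*=(u_*,z_*)$, and $U_*\in\K\cap\X_{\delta,E}$ by Lemma \ref{lem:wave}. Along it, $r(t_j)\rightharpoonup y_*=z_*+\delta^2\omega^{-1}\lambda_0$ and
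\[
\|\sqrt\omega\,r(t_j)\|^2\longrightarrow Q(U_*)=\|\sqrt\omega\,y_*\|^2\,.
\]
Hence $r(t_j)\to y_*$ in $\D(\sqrt\omega)$. Since $u(t_j)\to u_*$ in $L^2$, this proves \eqref{eq:attr}. The last statement follows from \eqref{eq:attr} and Lemma \ref{lem:wave}~iii).
\end{proof}

\begin{remark}\label{rem:inv}
Every invariant probability measure $\mu$ on $\X$ is carried by $\K$. Indeed, $\int\min(1,|\langle\xi,e^{-it\omega}\Lambda^\pm U\rangle|)\dd\mu(U)$ is independent of $t$ and tends to zero. So the difference between $\K^+$ and $\K^-$ found below is invisible to invariant measures. This is why it does not conflict with the quantum theorem of \cite{DG}.
\end{remark}

\section{Failure of asymptotic completeness}\label{sec:fail}

\subsection{The strong form}
We call a map on $\X_\delta$ \emph{odd} if it changes sign under $(u,z)\mapsto(-u,z)$.

\begin{thm}\label{thm:strong}
Let $\delta>0$, and fix one of the signs $\pm$.
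\begin{enumerate}
\item For every $N\geq1$, every weakly continuous odd map $f:\X_{\delta,\delta^2e_N}\to\R^{2N-1}$ has a zero in $\K^\pm$.
\item For every $p\in[0,1]$ there is $(u,z)\in\K^\pm\cap\X_\delta$ with $|\langle\psi_z,u\rangle|=p\,\delta$.
\end{enumerate}
In particular, $\K^\pm\cap\X_\delta$ contains states that are not stationary.
\end{thm}

\begin{proof}
Let $S$ be the sphere $\|v\|=\delta$ in a complex $N$-dimensional subspace of $\D(\sqrt h)$, and let $E=\max_{v\in S}\langle v,hv\rangle$. Define
\[
R_T(v)=\Phi_{-T}(v,-\omega^{-1}F_v)\,,\qquad v\in S\,.
\]
By \eqref{eq:energy}, $R_T$ maps $S$ continuously into $\X_{\delta,E}$. Replacing $v$ by $-v$ changes the sign of its first component only. By \eqref{eq:cook}, for $\xi\in\mathcal T$,
\[
\langle\xi,\Lambda^\pm R_T(v)\rangle=-\langle\xi_T,\omega^{-1}F_v\rangle+O(|T|^{-\nu})\longrightarrow0\qquad(T\to\pm\infty)\,,
\]
uniformly for $v\in S$. So if $T_j\to\pm\infty$ and $v_j\in S$, every weak limit point of $R_{T_j}(v_j)$ belongs to $\K^\pm\cap\X_{\delta,E}$.

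For i), take the span of the first $N$ eigenfunctions of $h$. By the Borsuk--Ulam theorem, the odd map $f\circ R_T:S^{2N-1}\to\R^{2N-1}$ has a zero for every $T$. Now let $T\to\pm\infty$.

For ii), take a two-dimensional subspace containing the first component $u_\delta$ of a ground state. The map $f(u,z)=\langle\psi_z,u\rangle\in\mathbb C$ is odd and weakly continuous. Since ground states are stationary, $|f(R_Tu_\delta)|=\delta$. By the Borsuk--Ulam theorem, $f\circ R_T$ vanishes somewhere on $S\simeq S^3$. As $S$ is connected, $|f\circ R_T|$ takes the value $p\delta$. Again let $T\to\pm\infty$.

Finally, for a stationary state $u$ is an eigenfunction of $h+\varphi_z$, so $p$ is $0$ or $1$.
\end{proof}

Statement i) says that $\K^\pm\cap\X_{\delta,\delta^2e_N}$ has Krasnoselskii genus at least $2N$. The radiationless sets are therefore always infinite dimensional.

\subsection{The weak form}
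A single allowed transition is enough to separate $\K^+$ from $\K^-$.

\begin{thm}\label{thm:weakAC}
Let $\psi,\psi'$ be normalized eigenfunctions of $h$ with eigenvalues $e,e'$, and suppose that $\tau=e-e'>m$. Assume that $e+\tau$ is not an eigenvalue of $h$, and that
\[
A:=\int\lambda_x(k_0)\,\psi(x)\overline{\psi'(x)}\dd x\neq0\qquad\text{for some $k_0$ with }\omega(k_0)=\tau\,.
\]
Then for all sufficiently small $\delta>0$, neither of the sets $\K^\pm\cap\X_\delta$ contains the other.
\end{thm}

\begin{proof}
Suppose that $\K^+\cap\X_{\delta_j}\subset\K^-$ for a sequence $\delta_j\to0$. The opposite inclusion is excluded in the same way. Choose $N$ with $e_N=e<e_{N+1}$, let $P$ be the projection onto the first $N$ eigenfunctions, and fix $\eps>0$. The condition $Pu\in\mathbb C(\psi+\eps\psi')$ amounts to $2N-2$ real linear equations. By Theorem \ref{thm:strong} it is satisfied by some $U_j\in\K^+\cap\X_{\delta_j,\delta_j^2e}$, and by assumption $U_j\in\K$.

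By \eqref{eq:energy}, the functions $v_j=u_j/\delta_j$ satisfy $\langle v_j(t),hv_j(t)\rangle\leq e+O(\delta_j^2)$, and $\|z_j(t)\|=O(\delta_j)$, uniformly in $t$. Along a subsequence, $v_j(t)\to v(t)=e^{-ith}v$ in $L^2$ for all $t$, where $\|v\|=1$ and $\langle v,hv\rangle\leq e$. Thus $v=c(\psi+\eps\psi')+w$ with
\begin{equation}\label{eq:w}
Pw=0\,,\qquad(e_{N+1}-e)\|w\|^2\leq\tau\eps^2|c|^2\,,\qquad c\neq0\,.
\end{equation}

Since $\Lambda^+U_j=\Lambda^-U_j$, formula \eqref{eq:cook} gives $\int_\R\langle\xi_t,F_{v_j(t)}\rangle\dd t=0$ for $\xi\in\mathcal T$. This passes to the limit by dominated convergence. Replacing $\xi$ by $\xi_{-s}$, we get $\int_\R\langle\xi_t,F_{v(t+s)}\rangle\dd t=0$ for all $s$. Multiply by $e^{i\tau s}$ and take the mean value in $s$. The result is
\[
\int_\R e^{-i\tau t}\langle\xi_t,F^\tau\rangle\dd t=0\,,\qquad F^\tau=\int\lambda_x\rho^\tau(x)\dd x\,,\qquad\rho^\tau=\sum_{a}(P_av)\,\overline{P_{a-\tau}v}\,,
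\]
where $P_a$ is the projection onto $\ker(h-a)$. By Fourier inversion, the first integral equals $2\pi\int_{\omega=\tau}\bar\xi F^\tau|\nabla\omega|^{-1}\dd S$. The continuous function $F^\tau$ therefore vanishes on the sphere $\omega=\tau$.

Because $P_{e+\tau}=0$ and $P_ew=0$, the sum $\rho^\tau$ contains no cross term between $w$ and $\psi$ or $\psi'$. Hence $\|\rho^\tau-\eps|c|^2\psi\overline{\psi'}\|_{L^1}\leq\|w\|^2$. With \eqref{eq:w} we obtain
\[
0=F^\tau(k_0)=|c|^2\big(\eps A+O(\eps^2)\big)\,,
\]
with a constant independent of $\eps$. This is impossible for small $\eps$.
\end{proof}

\begin{corollary}\label{cor:harm}
Let $n=d\geq2$ and $V=1+\sum_ja_j^2x_j^2$, where $a_1,\dots,a_d>0$ are rationally independent. For every $m>0$ and every $\chi\not\equiv0$, we have $\K^+\neq\K^-$.
\end{corollary}

\begin{proof}
Let $\psi,\psi'$ be the Hermite functions with indices $(p,0,0,\dots)$ and $(0,q,0,\dots)$, where $p,q\geq1$. The differences $\tau=2(pa_1-qa_2)$ are dense in $\R$. We can thus arrange that $\tau=\omega(k_0)$, where $k_0$ lies in the nonempty open set $\{k:k_1k_2\chi(k)\neq0\}$. The number $e+\tau$ corresponds to the index $(2p,-q,0,\dots)$, so it is not an eigenvalue. The Fourier transform of $\psi\overline{\psi'}$ is a nonzero multiple of $k_1^pk_2^q\exp(-\sum_jk_j^2/4a_j)$. Hence $A\neq0$.
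\end{proof}

\subsection{Rotating solutions}
One could still hope that $\K=\St$. A compactly supported cutoff is an obstruction to this, because fast oscillations cannot radiate.

\begin{thm}\label{thm:rot}
Let $n=d\geq2$ and $V=1+|x|^4$, and let $\chi\in C_0^\infty$ be real, radial and nonzero. For all small $\delta>0$ there is a solution of mass $\delta$ whose orbit has compact closure in $\X$, disjoint from $\St$. In particular $\K\neq\St$.
\end{thm}

\begin{proof}
Let $L$ be the angular momentum in the plane of the first two coordinates, acting on functions of $x$ or of $k$. It is infinitesimally form bounded with respect to $h$. So the lowest eigenvalue $\epsilon_\ell$ of $h$ on the sector $L=\ell$ satisfies $\epsilon_\ell/|\ell|\to\infty$. By the Perron--Frobenius argument in cylindrical coordinates, $\epsilon_\ell$ is simple in its sector. Its eigenfunction $\phi_\ell$ can be chosen invariant under $v\mapsto\overline{v(x_1,-x_2,x_3,\dots)}$.

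Let $M=\max_{\supp\chi}\omega$, and choose $\ell_0\geq1$ such that $\epsilon_\ell-\epsilon_0>M$ for all $\ell\geq\ell_0$. Let $\Omega_0=\min_{\ell\geq\ell_0}(\epsilon_\ell-\epsilon_0)/\ell$, and let $q$ be the largest $\ell$ at which the minimum is attained. Denote by $\mathcal Q$ the real subspace of $\D(\sqrt h)$ of functions invariant under the above conjugation and under rotation by $2\pi/q$. On $\mathcal Q$, the kernel of $h-\Omega_0L-\epsilon_0$ is spanned by $\phi_0$ and $\phi_q$.

For $v\in\mathcal Q$, the function $F_v$ is supported in $\supp\chi$ and has angular momenta in $q\mathbb Z$. Since $q\Omega_0>M$, the operator $\omega-\Omega L$ is boundedly invertible on such functions for $\Omega$ near $\Omega_0$. Thus $\zeta(v,\Omega)=-(\omega-\Omega L)^{-1}F_v$ depends smoothly on $(v,\Omega)$. The potential $\varphi_\zeta$ is invariant under the rotation and under $x_2\mapsto-x_2$. Consider the equation in $\mathcal Q^*$
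\[
\big(h-\Omega L-\mu+s\,\varphi_{\zeta(v,\Omega)}\big)v=0\,,\qquad v=\phi_0+\phi_q+w\,,\qquad w\perp\phi_0,\phi_q\,.
\]
For $s=0$ it is solved by $(w,\mu,\Omega)=(0,\epsilon_0,\Omega_0)$. At this point the derivative is
\[
(\dot w,\dot\mu,\dot\Omega)\longmapsto(h-\Omega_0L-\epsilon_0)\dot w-\dot\mu(\phi_0+\phi_q)-\dot\Omega\,q\phi_q\,,
\]
which is invertible. The implicit function theorem gives a solution for each small $s>0$, depending continuously on $s$. Then
\[
u(t)=\sqrt s\,e^{-i\mu t}e^{-i\Omega tL}v\,,\qquad z(t)=s\,e^{-i\Omega tL}\zeta
\]
solves \eqref{eq:skg}, and its mass takes all small values as $s$ varies. The orbit closure is compact. On it, the components along $\phi_0$ and $\phi_q$ are nonzero and oscillate at different frequencies, so no point of it is stationary. The orbit lies in $\K$ by Lemma \ref{lem:wave}~iii).
\end{proof}

\section{Soliton resolution}\label{sec:sol}

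\subsection{Nucleons on a line}
We now add the following hypotheses to Assumption \ref{hyp:1}. An example is $V(x)=\cosh x$ with a Gaussian cutoff.

\begin{hyp}\label{hyp:2}
We have $n=1$ and $d\geq3$. For some $c>0$:
\begin{itemize}
\item[(A4)] $V\in C^1(\R)$, and $V(x)\geq c\,e^{cx}$ for $x\geq0$.
\item[(A5)] $\chi$ is even, and $0<\chi(k)\leq c^{-1}e^{-c|k|}$ for all $k$.
\end{itemize}
\end{hyp}

\begin{thm}\label{thm:sol}
Under Assumption \ref{hyp:2}, $\K^+\cap\K^-=\St$. Consequently, for every $\delta>0$ and every $U\in\X_\delta$,
\[
\lim_{t\to\pm\infty}\dist_\Y\Big(\big(u(t),\,z(t)-e^{-it\omega}\Lambda^\pm U\big),\ \St\cap\X_\delta\Big)=0\,.
\]
\end{thm}

We begin with two tools. The first is a uniqueness property of the Fourier transform:
\begin{equation}\label{eq:uniq}
f\in L^1\big((1+e^{cx})\dd x\big)\ \text{ and }\ \hat f=0\ \text{on an interval}\quad\Longrightarrow\quad f=0\,.
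\end{equation}
Indeed, $\hat f$ is holomorphic in a strip on one side of the real axis and continuous up to the axis, so the reflection principle applies.

The second concerns the spectrum in time. For $\hat\theta\in C_0^\infty(\R)$ let $\theta(t)=\int e^{it\tau}\hat\theta(\tau)\dd\tau$ and $f_\theta=\int\theta(t)f(t)\dd t$. A tempered function $f$ has \emph{spectrum} in a closed set if $f_\theta=0$ whenever $\supp\hat\theta$ is disjoint from that set. For scalar $f$, let $\beta(f)$ be the supremum of its spectrum, with $\beta(0)=-\infty$. Real functions have symmetric spectrum. Functions with compact spectrum are smooth and polynomially bounded. For two such functions, Titchmarsh's theorem \cite[Theorem 4.3.3]{H1} states that
\begin{equation}\label{eq:titch}
\beta(fg)=\beta(f)+\beta(g)\,.
\end{equation}
Let $f\in L^\infty_tL^1_x$. By Fubini's theorem and separability, $f$ has spectrum in a given set, as a distribution in $x$ on an interval $I$, if and only if $f(\cdot,x)$ does for almost every $x\in I$. For bounded continuous $f$, the latter then holds for every $x\in I$.

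\begin{proof}[Proof of Theorem \ref{thm:sol}]
By Theorem \ref{thm:attr} and Lemma \ref{lem:wave}, it suffices to show that every $U\in\K$ is stationary. If $u=0$ then $z=\Lambda^+U=0$, so assume $u\neq0$. Write $\rho=|u|^2$ and $\varphi(t,x)=\varphi_{z(t)}(x)$. The functions $\rho$, $\varphi$ and $\varphi_x$ are bounded and continuous on $\R^2$.

\smallskip
\emph{Step 1: $\rho$ and $\varphi$ have spectrum in $[-m,m]$.}
By \eqref{eq:cook},
\begin{equation}\label{eq:norad}
\int_\R\langle\xi_t,F_{u(t)}\rangle\dd t=0\qquad\text{for all }\xi\in\mathcal T\,.
\end{equation}
Write $k=(p,k')\in\R\times\R^{d-1}$. Let $\hat\theta\in C_0^\infty((m,\infty))$, and let $f\in C_0^\infty(\R)$ be supported so close to $0$ that $k'\neq0$ on the support of $\hat\theta(\omega(k))f(p)$. Since $\chi>0$, we can define $\xi\in\mathcal T$ by
\[
\bar\xi(k)\,\chi(k)\,\omega(k)^{1/2}|k'|^{d-3}=\hat\theta(\omega(k))f(p)\,.
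\]
In the coordinates $p$, $\omega$ and $\sigma=k'/|k'|$, we have $\mathrm dk=\omega|k'|^{d-3}\dd p\dd\omega\dd\sigma$. Thus \eqref{eq:norad} becomes
\[
\int f(p)\int e^{ipx}\rho_\theta(x)\dd x\dd p=0\,.
\]
So the Fourier transform of $\rho_\theta$ vanishes near $0$. By (A4) and the energy bound, \eqref{eq:uniq} applies, and $\rho_\theta=0$. Since $\rho$ is real, it has spectrum in $[-m,m]$.

If $\supp\hat\theta$ is disjoint from $[-m,m]$, it follows that $Z(t)=\int\theta(s)z(t+s)\dd s$ solves $i\partial_tZ=\omega Z$. Hence $e^{it\omega}Z(t)$ is constant. It tends weakly to zero as $t\to\infty$, because $\Lambda^+U=0$. So $Z=0$, and $z$ and $\varphi$ have spectrum in $[-m,m]$.

\smallskip
\emph{Step 2: $\varphi$ does not depend on time.}
Introduce the current $j=\Im(\bar uu_x)$ and the kinetic energy density $\kappa=|u_x|^2$. Both belong to $L^\infty_tL^1_x$, as does $\rho_x$. They satisfy
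\begin{gather}
\rho_t+2j_x=0\,,\label{eq:cont}\\
j_t=\tfrac12\rho_{xxx}-2\kappa_x-\rho V'-\rho\,\varphi_x\,,\label{eq:mom}\\
\rho\,\kappa=\tfrac14\rho_x^2+j^2\,.\label{eq:alg}
\end{gather}
The last identity is $|\bar uu_x|^2=(\Re\,\bar uu_x)^2+(\Im\,\bar uu_x)^2$. The first two hold in the sense of distributions. They follow by mollifying $u$ in $x$, since $u$ and $(V+\varphi)u$ belong to $C(\R;H^1_{\rm loc})$.

Let $\beta_0=\sup_x\beta(\rho(\cdot,x))\in[0,m]$. Then $\rho_x$ has spectrum in $[-\beta_0,\beta_0]$. If $\supp\hat\theta$ is disjoint from this interval, \eqref{eq:cont} shows that the integrable function $j_\theta$ is constant in $x$, hence zero. So $j$ also has spectrum in $[-\beta_0,\beta_0]$. In the same way, \eqref{eq:mom} and Step 1 show that $\kappa$ has spectrum in $[-2m,2m]$.

Fix $\eps>0$. Since each $\rho_\theta$ is continuous, there is an open interval $I$ on which
\begin{equation}\label{eq:I}
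\beta(\rho(\cdot,x))>\beta_0-\eps\,.
\end{equation}
For almost every $x\in I$, the right side of \eqref{eq:alg} has spectrum in $[-2\beta_0,2\beta_0]$. By \eqref{eq:titch} and \eqref{eq:I}, we get $\beta(\kappa(\cdot,x))\leq\beta_0+\eps$. So on $I$, every term of \eqref{eq:mom} other than $\rho\varphi_x$ has spectrum in $[-\beta_0-\eps,\beta_0+\eps]$. The same is then true of $\rho\varphi_x$. Applying \eqref{eq:titch} and \eqref{eq:I} again,
\[
\beta(\varphi_x(\cdot,x))\leq2\eps\qquad\text{for all }x\in I\,.
\]
By (A5), each function $(\varphi_x)_\theta$ is real analytic in $x$. Therefore $\varphi_x$ has spectrum in $[-2\eps,2\eps]$ on the whole line. As $\eps$ is arbitrary and $\varphi_x$ is bounded, $\varphi_x$ is independent of $t$. Since $\varphi(t,x)\to0$ as $|x|\to\infty$, so is $\varphi$.

\smallskip
\emph{Step 3: $\rho$ does not depend on time.}
Now $u(t)=\sum_le^{-i\mu_lt}u_l$ in $L^2$, where the $u_l$ are eigenfunctions of $h+\varphi$ with distinct eigenvalues $\mu_l$. Hence $\rho$ is almost periodic with values in $L^1$. Let
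\[
\rho^\tau=\lim_{T\to\infty}\frac1T\int_0^Te^{i\tau t}\rho(t)\dd t\,,\qquad F^\tau=\int\lambda_x\rho^\tau(x)\dd x\,.
\]
By Step 1, $\rho^\tau=0$ for $|\tau|>m$. Let $0<|\tau|\leq m$, and define $z^{\pm\tau}$ as weak limits of the corresponding means of $z$, along a common subsequence. The meson equation and Step 2 give
\[
(\omega\mp\tau)z^{\pm\tau}=-F^{\pm\tau}\,,\qquad\langle\lambda_x,z^\tau\rangle+\langle z^{-\tau},\lambda_x\rangle=0\,.
\]
Integrate the last identity against $\overline{\rho^\tau}=\rho^{-\tau}$. This yields
\[
\int(\omega-\tau)|z^\tau|^2\dd k+\int(\omega+\tau)|z^{-\tau}|^2\dd k=0\,.
\]
Both weights are positive for $k\neq0$. So $z^\tau=0$ and $F^\tau=0$, and $\rho^\tau=0$ because $\chi>0$. Thus $\rho$ is independent of $t$.

\smallskip
\emph{Step 4: conclusion.}
By \eqref{eq:cont} and integrability, $j=0$. On an interval where $\rho>0$, the phase of $u(t,\cdot)$ is therefore constant, so $u(t,x)=a(t)\sqrt{\rho(x)}$. Taking mean values in time, each $u_l$ is a multiple of $\sqrt\rho$ on this interval. An eigenfunction cannot vanish on an interval, and eigenfunctions with different eigenvalues cannot be proportional on one. So there is only one $u_l$. Finally, $z(t)+\omega^{-1}F_u$ solves the free equation, and it vanishes because $\Lambda^+U=0$. Hence $U\in\St$.
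\end{proof}

Combining this with Theorem \ref{thm:strong}, we obtain spontaneous transitions at every mass.

\begin{corollary}
Under Assumption \ref{hyp:2}, for every $\delta>0$ there is a solution of mass $\delta$ with $\Lambda^-U=0$ and $\Lambda^+U\neq0$. It converges to $\St$ in $\Y$ as $t\to-\infty$, and to $\St$ plus a nonzero free wave as $t\to+\infty$.
\end{corollary}

\begin{proof}
A nonstationary element of $\K^-\cap\X_\delta$ cannot belong to $\K^+$.
\end{proof}

\subsection{Elongated traps}
Theorem \ref{thm:sol} has a consequence in the setting of \cite{AFO}. Let $V$ and $\chi$ satisfy Assumption \ref{hyp:2}, and let $\St$ be the corresponding set of stationary states. Fix $\vartheta\in C_0^\infty(\R^d)$ equal to $1$ near the origin. Consider \eqref{eq:skg} with $n=d$ and
\[
V_\eps(x_1,x')=V(x_1)+\eps^{-4}|x'|^2\,,\qquad\chi_\eps(k)=\vartheta(\eps k)\chi(k)\,.
\]
Let $g_\eps$ be the normalized ground state of $-\Delta_{x'}+\eps^{-4}|x'|^2$. Its energy is $E_\eps=(d-1)\eps^{-2}$.

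\begin{corollary}\label{cor:cigar}
For all $\delta,E,\eta>0$ there is $\eps_0>0$ with the following property. If $\eps<\eps_0$, every solution of mass $\delta$ and energy at most $\delta^2E_\eps+E$ satisfies
\[
\limsup_{|t|\to\infty}\ \inf\big\{\|u(t)-v\otimes g_\eps\|:(v,\zeta)\in\St\cap\X_\delta\big\}\leq\eta\,.
\]
\end{corollary}

\begin{proof}
Suppose not. By Lemma \ref{lem:wave}~ii), along a sequence $\eps\to0$ there are solutions $(u_\eps,z_\eps)$ with these bounds and with $\Lambda^\pm=0$, for which the infimum at $t=0$ is at least $\eta$.

The transverse spectral gap is $2\eps^{-2}$. So the energy bound gives, uniformly in $t$,
\[
u_\eps=e^{-itE_\eps}v_\eps\otimes g_\eps+O_{L^2}(\eps)\,,\qquad\big\||x'|u_\eps\big\|=O(\eps)\,,\qquad\|(v_\eps,z_\eps)\|_\X=O(1)\,,
\]
where $v_\eps$ is defined by projection onto $g_\eps$. The form factors of the two systems differ by $O(|x'|+\eps)$ in $L^2(\R^d)$. Hence $(v_\eps,z_\eps)$ solves the system on the line up to errors $O(\eps)$ in $\mathscr Z$. By Lemma \ref{lem:weak}, a subsequence converges weakly at all times to a solution $(v,\zeta)$ of mass $\delta$.

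The bound in \eqref{eq:cook} is uniform in $\eps$. So the identities $\langle\xi,z_\eps(0)\rangle=i\int_0^{\pm\infty}\langle\xi_t,F_{u_\eps(t)}\rangle\dd t$ pass to the limit, and $(v,\zeta)\in\K=\St$. Since $\|u_\eps(0)-v(0)\otimes g_\eps\|\to0$, this is a contradiction.
\end{proof}

\section{Radiative decay}\label{sec:decay}

We keep Assumption \ref{hyp:2}, and we set
\[
g=\inf_j(e_{j+1}-e_j)\,,\qquad b=\int_{\R^d}\frac{\chi(k)^2}{|k|^2}\dd k\,.
\]

\begin{hyp}\label{hyp:3}
The mass $\delta>0$ satisfies $8b\delta^2<g-m$.
\end{hyp}

This requires $g>m$, so that every transition between levels of $h$ can emit a meson. For $V=\cosh x$ the spacings tend to infinity, and the requirement holds for all small $m$.

Excited stationary states never decay, so an exceptional set of data is unavoidable. Let $\mathsf N(u,z)=(\delta u/\|u\|,z)$ for $u\neq0$. We call a subset of $\X_\delta$ \emph{negligible} if it is meagre in $\X_\delta$, and its preimage under $\mathsf N$ is null for every Gaussian measure on $\X$ with full support.

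\begin{thm}\label{thm:decay}
Under Assumptions \ref{hyp:2} and \ref{hyp:3}, the ground state $(u_\delta,z_\delta)$ is unique up to the phase of $u_\delta$. For all $U\in\X_\delta$ outside a negligible set,
\[
\lim_{t\to\pm\infty}\Big(\inf_{\alpha\in\R}\|u(t)-e^{i\alpha}u_\delta\|+\big\|\sqrt\omega\,\big(z(t)-z_\delta-e^{-it\omega}\Lambda^\pm U\big)\big\|\Big)=0\,.
\]
\end{thm}

Dominated convergence then gives the identity asked for in the second problem of \cite{AFO}.

\begin{corollary}
Under the same assumptions, let $\mu$ be the image under $\mathsf N$ of a probability measure that is absolutely continuous with respect to a Gaussian measure on $\X$ with full support. Let $\mu_t=(\Phi_t)_*\mu$. For every bounded, weakly sequentially continuous function $a$ on $L^2(\R^d)$,
\[
\lim_{|t|\to\infty}\int a(z)\dd\mu_t(u,z)=a(z_\delta)\,.
\]
\end{corollary}

\subsection{Stationary states and their instability}
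Put $g'=g-4b\delta^2$, so that $g'>m+4b\delta^2$.

\begin{lemma}\label{lem:stat}
For each $j\geq1$ there is exactly one circle $\St_j=\{(e^{i\alpha}u,z):\alpha\in\R\}\subset\St\cap\X_\delta$ for which $u$ is the $j$-th eigenfunction of $h+\varphi_z$. The spacings of this operator are at least $g'$. The circle $\St_1$ is the set of ground states. For every $U\in\X_\delta$, the curve $(u(t),z(t)-e^{-it\omega}\Lambda^+U)$ converges in $\Y$ to one of the circles $\St_j$ as $t\to+\infty$.
\end{lemma}

\begin{proof}
For real $\rho\in L^1$, let $\varphi[\rho]$ be the potential $\varphi_z$ with $z=-\omega^{-1}\int\lambda_x\rho(x)\dd x$. Then $\|\varphi[\rho]\|_\infty\leq2b\|\rho\|_{L^1}$. If $\varphi$ is real and $\|\varphi\|_\infty\leq2b\delta^2$, the spacings of $h+\varphi$ are at least $g'$. By first order perturbation theory, its normalized $j$-th eigenfunction $\phi_j(\varphi)$ satisfies
\[
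\big\||\phi_j(\varphi)|^2-|\phi_j(\tilde\varphi)|^2\big\|_{L^1}\leq\frac2{g'}\,\|\varphi-\tilde\varphi\|_\infty
\]
on this ball. So $\varphi\mapsto\varphi[\delta^2|\phi_j(\varphi)|^2]$ is a contraction of the ball, with constant $4b\delta^2/g'<1$. Its fixed point gives $\St_j$.

Ground states have $j=1$, as noted in Section \ref{sec:model}. The energy of $\St_j$ tends to infinity with $j$, so $\X_{\delta,E}$ contains finitely many of these disjoint circles. The last statement follows from Theorems \ref{thm:attr} and \ref{thm:sol} and continuity in time.
\end{proof}

Fix $j\geq2$ and $(u_*,z_*)\in\St_j$ with $u_*$ real. Let $\mu$ be its eigenvalue, and let $h_*$ be the restriction of $h+\varphi_{z_*}-\mu$ to $u_*^\perp$. Then $|h_*|\geq g'$, and $h_*$ has $j-1$ negative eigenvalues. Define $B:u_*^\perp\to L^2(\R^d)$ by $Bv=\int\lambda_xu_*v\dd x$. Its adjoint $B^*w$ is the projection of $u_*\langle\lambda_{(\cdot)},w\rangle$ onto $u_*^\perp$.

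We decompose $v=v_1+iv_2$ into real and imaginary parts. We decompose $w=w_1+iw_2$ in the same way with respect to the conjugation $Jw(k)=\overline{w(-k)}$, which fixes $\lambda_x$. Modulo the phase, the linearization of \eqref{eq:skg} at $(u_*,z_*)$ reads
\begin{equation}\label{eq:lin}
\dot v_1=h_*v_2\,,\quad\dot v_2=-h_*v_1-2B^*w_1\,,\qquad\dot w_1=\omega w_2\,,\quad\dot w_2=-\omega w_1-2Bv_1\,.
\end{equation}

\begin{lemma}\label{lem:unst}
The complexification of \eqref{eq:lin} has a nonzero finite energy solution proportional to $e^{\varkappa t}$, with $\Re\,\varkappa>0$.\end{lemma}

\begin{proof}
Let $\sigma=\operatorname{sgn}h_*$ and $C=2\omega^{1/2}B|h_*|^{1/2}$. The operator $C$ is bounded, because $B^*\omega^{1/2}$ maps $L^2$ boundedly into $\D(\sqrt h)$. On $u_*^\perp\oplus L^2(\R^d)$, consider
\[
\mathsf A=\begin{pmatrix}h_*^2&\sigma C^*\\ C&\omega^2\end{pmatrix},\qquad\mathsf J=\begin{pmatrix}\sigma&0\\0&1\end{pmatrix}.
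\]
Then $\mathsf J\mathsf A$ is self-adjoint, and $\mathsf J$ is a self-adjoint involution whose negative subspace has finite dimension $j-1\geq1$. Pontryagin's theorem \cite{Po} states that in this situation $\mathsf A$ has an invariant subspace of dimension $j-1$ in its domain. In particular, $\mathsf A$ has an eigenvector $(f,y)$, with eigenvalue $\zeta\in\mathbb C$. The functions $v=|h_*|^{1/2}f$ and $w=\omega^{1/2}y$ satisfy
\begin{equation}\label{eq:eig}
(h_*-\zeta h_*^{-1})v=-2B^*w\,,\qquad(\omega^2-\zeta)w=-2\omega Bv\,.
\end{equation}
Here $v\neq0$, since $\omega^2$ has no eigenvalues. We claim that $\zeta\notin[0,\infty)$.

Suppose that $\zeta>m^2$. Since $w\in L^2$, the continuous function $Bv$ must vanish on the sphere $\omega^2=\zeta$. So the Fourier transform of $u_*v$ vanishes on an interval, and $u_*v=0$ by \eqref{eq:uniq}. The zeros of $u_*$ are isolated, so $v=0$, a contradiction.

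Suppose that $0\leq\zeta\leq m^2$. The second equation in \eqref{eq:eig} gives $|w|\leq2\delta\|v\|\,\omega^{1/2}\chi/|k|^2$. Hence
\[
(g'-m)\|v\|\leq\|(h_*-\zeta h_*^{-1})v\|=\|2B^*w\|\leq4b\delta^2\|v\|\,.
\]
This contradicts Assumption \ref{hyp:3}.

We can therefore write $\zeta=-\varkappa^2$ with $\Re\,\varkappa>0$. Then $e^{\varkappa t}(v,\varkappa h_*^{-1}v,w,\varkappa\omega^{-1}w)$ solves \eqref{eq:lin}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:decay}}
The system is reversible under $(u,z)\mapsto(\bar u,Jz)$, so we only consider $t\to+\infty$. By Lemma \ref{lem:stat}, it suffices to show that for each $j\geq2$ the data attracted by $\St_j$ form a negligible set.

\smallskip
\emph{Step 1: removing the phase.}
Let $\W$ be the real Banach space of pairs $(\gamma,w)$, where $\gamma$ is a self-adjoint trace class operator on $L^2(\R)$ and $w\in L^2(\R^d)$. Put $\Pi(u,z)=(|u\rangle\langle u|,z)$ and $\gamma_*=|u_*\rangle\langle u_*|$. For two solutions $U^{(1)}$ and $U^{(2)}$, the difference $(\gamma,w)=\Pi U^{(1)}-\Pi U^{(2)}$ is a mild solution of the linear system
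\begin{equation}\label{eq:diff}
i\dot\gamma=[h+\varphi_{z^{(1)}},\gamma]+\big[\varphi_w,|u^{(2)}\rangle\langle u^{(2)}|\big]\,,\qquad i\dot w=\omega w+\Tr(\lambda_{(\cdot)}\gamma)\,.
\end{equation}
Let $\mathsf M$ be the time one propagator of \eqref{eq:diff} with the frozen coefficients $z^{(1)}=z_*$ and $u^{(2)}=u_*$.

Without the term $[\varphi_w,\gamma_*]$, the frozen system is triangular with isometric diagonal. Its propagator then grows at most linearly, and has spectral radius one. The omitted term is a compact operator, because $w\mapsto\varphi_wu_*$ is Hilbert--Schmidt. By Duhamel's formula and the analytic Fredholm theorem, the spectrum of $\mathsf M$ outside the closed unit disk is discrete. It contains $e^\varkappa$, because the injective map
\[
(v,w)\longmapsto D\Pi(u_*,z_*)(v,w)=\big(|v\rangle\langle u_*|+|u_*\rangle\langle v|,\ w\big)\,,\qquad v\perp u_*\,,
\]
sends solutions of \eqref{eq:lin} to solutions of the frozen system.

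Split the spectrum along a circle of radius between $1$ and $|e^\varkappa|$. We obtain an invariant decomposition $\W=\W_{\rm u}\oplus\W_{\rm s}$, numbers $1<r_1<r_2$, and an equivalent norm such that
\[
\|\mathsf Ma\|\geq r_2\|a\|\quad\text{on }\W_{\rm u}\,,\qquad\|\mathsf Ma\|\leq r_1\|a\|\quad\text{on }\W_{\rm s}\,.
\]
The real or the imaginary part of the solution in Lemma \ref{lem:unst} gives $(v_0,w_0)\in\X$ with $v_0\perp u_*$ and
\[
a_0:=D\Pi(u_*,z_*)(v_0,w_0)\in\W_{\rm u}\smallsetminus\{0\}\,.
\]
Let $\mathcal C$ be the open cone $\{a:\|a_{\rm u}\|>\|a_{\rm s}\|\}$. Every operator close enough to $\mathsf M$ maps $\mathcal C$ into itself, and multiplies $\|a_{\rm u}\|$ on $\mathcal C$ by at least $r_1$.

\smallskip
\emph{Step 2: trapped solutions.}
For $\eta>0$, define the closed set
\[
\Sigma=\Big\{U\in\X_\delta:\ \big\||u(t)\rangle\langle u(t)|-\gamma_*\big\|_{\rm tr}+\|\varphi_{z(t)}-\varphi_{z_*}\|_\infty\leq\eta\ \text{ for all }t\geq0\Big\}\,.
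\]
Free waves produce potentials that tend to zero uniformly, by \eqref{eq:disp}. So every solution attracted by $\St_j$ has its datum in $\bigcup_{T\in\mathbb N}\Phi_{-T}\Sigma$. For small $\eta$, the set $\Sigma$ has two properties.
\begin{itemize}
\item[(a)] If $U^{(1)},U^{(2)}\in\Sigma$, then $\Pi U^{(1)}-\Pi U^{(2)}\notin\mathcal C$. Indeed, all propagators of \eqref{eq:diff} over unit time intervals are within $O(\eta)$ of $\mathsf M$. A difference in $\mathcal C$ would grow exponentially, whereas both orbits are bounded.
\item[(b)] At each $U=(u,z)\in\Sigma$ there is a vector $Y$ tangent to $\X_\delta$ with $D\Pi(U)Y\in\mathcal C$. Indeed, $u$ is close in $L^2$ to some $e^{i\alpha}u_*$. Take $Y=(v,w_0)$, where $v$ is the projection of $e^{i\alpha}v_0$ onto $u^\perp$. Then $D\Pi(U)Y$ is close to $a_0$.
\end{itemize}

\smallskip
\emph{Step 3: negligibility.}
Fix $T$, and let $\mathcal A=(\Phi_T\circ\mathsf N)^{-1}\Sigma$ and $\Psi=\Pi\circ\Phi_T\circ\mathsf N$. The map $\Psi$ is $C^1$ on $\{u\neq0\}$, and $\Phi_T\circ\mathsf N$ is a submersion onto $\X_\delta$. By (b), for each $U_0\in\mathcal A$ there is $Y_0\in\X$ with $D\Psi(U_0)Y_0\in\mathcal C$. Choose balls $O\ni U_0$ and $O'\ni Y_0$ so small that all the vectors $D\Psi(U)Y$, with $U\in O$ and $Y\in O'$, lie in one ball contained in $\mathcal C$. If $U$ and $U+sY$ belong to $O$, with $s\neq0$ and $Y\in O'$, then $\Psi(U+sY)-\Psi(U)\in\mathcal C$. By (a), the set $\mathcal A\cap O$ meets each line with direction in $O'$ at most once.

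In particular $\mathcal A$ has empty interior. So the closed set $\Phi_{-T}\Sigma$ is nowhere dense in $\X_\delta$.

Now take a Gaussian measure with full support. Its Cameron--Martin space is dense, so it contains some $Y\in O'$. The translates $(\mathcal A\cap O)+sY$, $s\in\R$, are pairwise disjoint. By the Cameron--Martin theorem, they would all have positive measure if one of them did, which is impossible. Since countably many balls $O$ cover $\mathcal A$, this set is null. Taking the union over $T$ and $j$ completes the proof.\qed

\section{Some open problems}\label{sec:open}

\begin{enumerate}
\item \emph{Nucleons in the whole space.} Is $\K=\St$ for a given trap with $n=d$ and a positive cutoff? By Theorem \ref{thm:attr}, this is all that is missing for soliton resolution. The radiation then determines the space-time Fourier transform of $|u|^2$ only on the mass shell.

\item \emph{Polynomial traps on the line.} The exponential growth in (A4) is used only through \eqref{eq:uniq}. It could be dropped from Theorem \ref{thm:sol} if one proved that the densities of solutions in $\K$ decay exponentially.

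\item \emph{Convergence in the energy norm.} We do not exclude that a vanishing fraction of the nucleon mass carries a fixed amount of energy to ever higher levels. Ruling this out would be the natural first step towards exchanging the limits $\hslash\to0$ and $t\to\infty$ in the quantum model.

\item \emph{Large masses.} When Assumption \ref{hyp:3} fails, an excited state may have negative energy modes with frequency below $m$. Does almost every solution still converge to a local minimizer of the energy?
\end{enumerate}

{\footnotesize
\begin{thebibliography}{99}

\bibitem{AF} Z.~Ammari, M.~Falconi, \emph{Wigner measures approach to the classical limit of the Nelson model: convergence of dynamics and ground state energy}, J. Stat. Phys. 157 (2014).

\bibitem{AFO} Z.~Ammari, M.~Falconi, M.~Olivieri, \emph{Semiclassical analysis of quantum asymptotic fields in the Yukawa theory}, arXiv preprint (November 2021).

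\bibitem{BDB} L.~Bruneau, S.~De Bi\`evre, \emph{A Hamiltonian model for linear friction in a homogeneous medium}, Comm. Math. Phys. 229 (2002).

\bibitem{CM1} T.~Chen, A.~Mezher, \emph{Trapped bosons in mean field QED, nonlinear resonance cascades and dynamical BEC formation}, arXiv:2604.11756.

\bibitem{CM2} T.~Chen, A.~Mezher, \emph{Dynamical BEC formation and vanishing entropy for trapped bosons in non-relativistic QED via nonlinear resonance cascades}, arXiv:2610.17923.

\bibitem{CA} C.~Cheverry, Z.~Ammari, \emph{The Schr\"odinger--Klein--Gordon system revisited}, arXiv:2609.11658.

\bibitem{CKK} A.~Comech, A.~Komech, E.~Kopylova, \emph{Attractors of Hamiltonian nonlinear partial differential equations}, arXiv:2212.14152.

\bibitem{Cu} S.~Cuccagna, \emph{On instability of excited states of the nonlinear Schr\"odinger equation}, Phys. D 238 (2009).

\bibitem{DG} J.~Derezi\'nski, C.~G\'erard, \emph{Asymptotic completeness in quantum field theory. Massive Pauli--Fierz Hamiltonians}, Rev. Math. Phys. 11 (1999).

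\bibitem{FS} W.~Faris, B.~Simon, \emph{Degenerate and non-degenerate ground states for Schr\"odinger operators}, Duke Math. J. 42 (1975).

\bibitem{H1} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.

\bibitem{H2} L.~H\"ormander, \emph{Lectures on Nonlinear Hyperbolic Differential Equations}, Springer, 1997.

\bibitem{HS} M.~H\"ubner, H.~Spohn, \emph{Radiative decay: nonperturbative approaches}, Rev. Math. Phys. 7 (1995).

\bibitem{Ko} A.\,I.~Komech, \emph{Quantum jumps and attractors of the Maxwell--Schr\"odinger equations}, arXiv:1907.04297.

\bibitem{KK1} A.\,I.~Komech, A.\,A.~Komech, \emph{Global attractor for a nonlinear oscillator coupled to the Klein--Gordon field}, Arch. Ration. Mech. Anal. 185 (2007).

\bibitem{KK2} A.\,I.~Komech, A.\,A.~Komech, \emph{Global attraction to solitary waves for Klein--Gordon equation with mean field interaction}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).

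\bibitem{KSK} A.\,I.~Komech, H.~Spohn, M.~Kunze, \emph{Long-time asymptotics for a classical particle interacting with a scalar wave field}, Comm. Partial Differential Equations 22 (1997).

\bibitem{Po} L.\,S.~Pontryagin, \emph{Hermitian operators in spaces with indefinite metric}, Izv. Akad. Nauk SSSR Ser. Mat. 8 (1944).

\bibitem{SW} A.~Soffer, M.\,I.~Weinstein, \emph{Selection of the ground state for nonlinear Schr\"odinger equations}, Rev. Math. Phys. 16 (2004).

\bibitem{Tao} T.~Tao, \emph{A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations}, Dyn. Partial Differ. Equ. 4 (2007).

\bibitem{TY} T.-P.~Tsai, H.-T.~Yau, \emph{Stable directions for excited states of nonlinear Schr\"odinger equations}, Comm. Partial Differential Equations 27 (2002).

\end{thebibliography}}

\end{document}
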